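\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=3cm]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{open}{Open Problem}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\Pp}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cL}{\mathcal L}
\newcommand{\vol}{\operatorname{vol}}

\title{Limit shape and fluctuations of the graph distance in long range percolation in two and more dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study long range percolation on $\Z^d$, $d\ge2$, with connection probabilities of order $|x-y|^{-s}$ and $2d<s<2d+1$. We prove that the limit shape of the graph distance is strictly convex and has a $C^1$ boundary. In every direction, we determine the size of the fluctuations up to constants in terms of this shape, and we show that no subsequential limit law is Gaussian or stable. For a dense set of directions, the fluctuations at distance $n$ have exact order $n^{(d+1)/(2s-3d+1)}$. The proof is a multiscale argument adapted to the unknown limit shape, and it assumes nothing about curvature.
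\end{abstract}

\section{Introduction}

Rare long shortcuts can leave the linear growth of a random metric intact and still govern its fluctuations. Adhikari, Okada and Shiraishi \cite{AOS} found this mechanism in the trace of a random walk in four and five dimensions. They coupled the self-intersections of the walk with one-dimensional long range percolation and deduced stable limit laws for the graph distance. On a line, a geodesic passes by every shortcut, and the savings simply add up. In higher dimensions it has to make detours and choose among the shortcuts. Open Problem 3 of \cite{AOS} asks about this case, and suggests that stable limits may fail when the decay exponent $s$ is slightly larger than $2d$.

The model is as follows. Let $d\ge2$ and let $|\cdot|$ be the $\ell^1$ norm. Each pair $\{x,y\}\subset\Z^d$ is joined by an edge independently with probability $\pi(x-y)=\pi(y-x)$, where
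\[
 \pi(z)=1\quad\text{if }|z|=1,\qquad
 \beta^{-1}|z|^{-s}\le\pi(z)\le\beta|z|^{-s}\quad\text{for all }z\ne0,
\]
for some $\beta\ge1$. Let $D$ be the graph distance. Throughout the paper,
\[
 2d<s<2d+1,\qquad \kappa:=s-2d\in(0,1),\qquad \alpha:=s-d=d+\kappa .
\]

The first-order growth of $D$ is well understood. It is polylogarithmic for $d<s<2d$ \cite{Biskup}, polynomial and sublinear for $s=2d$ \cite{Baumler1,DFH}, and linear for $s>2d$ \cite{Berger}. In the last case $\mu(x):=\lim_n D(0,nx)/n$ extends to a norm on $\R^d$, and large graph balls approximate the \emph{limit shape} $\{\mu\le1\}$; see \cite{Baumler2}. We know of no earlier result on the regularity of this shape or on the order of the fluctuations when $d\ge2$.

These two questions are linked, because the price of a detour depends on the curvature of the shape. For first-passage percolation on a lattice, strict convexity and differentiability of the shape are classical problems, and many results on fluctuations take curvature as a hypothesis \cite{ADH}. In continuum models one can use rotations \cite{BSS} or shears \cite{BD}, but our model has neither symmetry. Our first theorem establishes both properties for it.

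\begin{thm}\label{thm:shape}
There are constants $1<a_1\le a_2<\infty$ and $c,C>0$ such that, for all orthonormal $u,v\in\R^d$ and $0<h\le1$,
\[
 c\,h^{a_2}\le \mu(u+hv)+\mu(u-hv)-2\mu(u)\le C\,h^{a_1}.
\]
In particular, the limit shape is strictly convex, and its boundary is $C^1$ with a H\"older continuous normal.
\end{thm}

To describe the fluctuations, consider the \emph{lens} of points that can be visited on the way from $0$ to $x$ at an extra cost of at most $t$, and its volume:
\[
 \cL(x,t):=\{z\in\R^d:\mu(z)+\mu(x-z)\le\mu(x)+t\},\qquad V(x,t):=\vol\cL(x,t).
\]
The expected number of edges longer than $t$ that start in $\cL(x,t)$ is of order $V(x,t)t^{-\alpha}$. Let $\sigma(x)$ be the unique positive solution of
\begin{equation}\label{eq:sigma}
 V(x,\sigma(x))=\sigma(x)^\alpha .
\end{equation}

\begin{thm}\label{thm:fluct}
There are $c,C>0$ such that the following hold.
\begin{enumerate}
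\item[(i)] For all $x$ and all $\lambda\ge0$,
\[
 \Pp\bigl(D(0,x)\ge\mu(x)+\lambda\sigma(x)\bigr)\le C\exp(-c\lambda^{1+1/\kappa}).
\]
\item[(ii)] For all $x$ and all $t$ with $\sigma(x)\le t\le c|x|$,
\[
 c\,V(x,t)t^{-\alpha}\le\Pp\bigl(D(0,x)\le\mu(x)-t\bigr)\le C\,V(x,t)t^{-\alpha}.
\]
\item[(iii)] The variables $(D(0,x)-\mu(x))/\sigma(x)$ are tight. Every subsequential limit as $|x|\to\infty$ is non-degenerate, and is neither Gaussian nor stable.
\end{enumerate}
\end{thm}

By convergence of types, no other centering or scaling gives a non-degenerate stable limit along any sequence. This confirms the suggestion in \cite{AOS}, for the graph distance, throughout the range $2d<s<2d+1$. Our last theorem identifies the exponent.

\begin{thm}\label{thm:exponent}
Let $\chi:=(d+1)/(2s-3d+1)$. For a dense set of unit vectors $u$, we have $\sigma(nu)\asymp n^\chi$ as $n\to\infty$. For Lebesgue-almost every unit vector $u$, we have $\liminf_n\sigma(nu)/n^\chi>0$.
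\end{thm}

\begin{rem}
The value of $\chi$ is the one predicted for growth models and polymers whose noise has tail index $\alpha$ \cite{Zhang,Krug,BBP}. For $d=2$ it equals $3/(2\alpha-1)$. Equation \eqref{eq:sigma} is the Flory balance of those papers, written for a general norm. The closest rigorous results known to us concern directed models with $\alpha<2$ in two dimensions \cite{HM,BT}, where the limit shape plays no role. We do not prove that the limit law is unique, or that the exponent is $\chi$ in every direction.
\end{rem}

We now outline the proofs. As in \cite{AOS}, we sort the edges by length and show that the longest usable ones dominate. The difficulty is to do this without knowing $\mu$. We subtract from $D$ a linear function $p\cdot x$ that is strictly dominated by $\mu$, and measure space by the convex body $\{x:\mu(x)-p\cdot x\le1\}$. Only the volume of this body enters the estimates. Concentration at lower scales limits the number of edges of each length on a cheap path. These counts then give concentration at the next scale, through Talagrand's inequality. The induction closes when $\kappa<1$.

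Next we show that $\E D(0,x)-\mu(x)\le C\sigma(x)$. We follow Alexander's convex hull method \cite{Alexander}, and a chaining argument removes its logarithmic loss. Bounds without such a loss were obtained for rotation-invariant planar models in \cite{BSS}.

The absence of a logarithm is what gives Theorem \ref{thm:shape}. Since $\E D(0,x)\ge\mu(x)$, downward fluctuations of size $\sigma(x)$ force upward ones of the same size. Upward fluctuations are subadditive, so
\[
 \sigma(y_1+y_2)\le C\bigl[\sigma(y_1)+\sigma(y_2)+\mu(y_1)+\mu(y_2)-\mu(y_1+y_2)\bigr].
\]
This is a constraint on the norm alone. A flat piece would violate it, since lenses are much larger in its middle than at its ends. More generally, it forces the second derivative of $\mu$ along lines to be a doubling measure.

\subsubsection*{Open Problems}

\begin{open}
Is $\mu$ of class $C^2$ away from the origin, with Hessian of rank $d-1$? This would give $\sigma(x)\asymp|x|^\chi$ in all directions.
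\end{open}

\begin{open}
Does the limit in Theorem \ref{thm:fluct}(iii) exist along each ray when $\pi(z)\sim\beta|z|^{-s}$? Does Theorem \ref{thm:shape} hold for $s\ge2d+1$?
\end{open}

Section \ref{sec:prelim} contains the notation and the convex geometry. Section \ref{sec:conc} proves the concentration estimates. Section \ref{sec:mean} compares $D$ with $\mu$ and proves parts (i) and (ii) of Theorem \ref{thm:fluct}. Section \ref{sec:shape} completes the proofs of all three theorems.

\section{Preliminary estimates and notation}\label{sec:prelim}

\subsection{Notation and basic definitions}

Constants $c,C\in(0,\infty)$ depend only on $d$ and $\pi$ unless we say otherwise, and they may change at each occurrence. We write $f\asymp g$ if $cg\le f\le Cg$. The Euclidean norm is $|\cdot|_2$, and
\[
 \nu:=1/(1+\kappa)\in(1/2,1).
\]

It is convenient to extend $D$ to $\R^d$. From now on, an \emph{edge} is an open edge $e=\{u,v\}$ of length $|e|:=|u-v|\ge2$. A \emph{path} $\gamma$ is a finite concatenation of edges and of straight segments in $\R^d$, in which no edge is used twice. Its \emph{cost} $w(\gamma)$ is the number of its edges plus the $\ell^1$ length of its segments. Its \emph{length} $\ell(\gamma)$ is the $\ell^1$ length of its edges and segments together. Put
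\[
 N_\rho(\gamma):=\#\{e\in\gamma:|e|>\rho\},\qquad
 S_\rho(\gamma):=\sum_{e\in\gamma,\ |e|>\rho}|e| .
\]
We call $\gamma$ a \emph{$\rho$-path} if $N_\rho(\gamma)=0$. Let $D_\rho(x,y)$ be the least cost of a $\rho$-path from $x$ to $y$. The minimum is attained, and $D:=D_\infty$ agrees with the graph distance on $\Z^d$. Each $D_\rho$ is a metric with $D_\rho(x,y)\le|x-y|$. For finite $\rho$, the variable $D_\rho(x,y)$ depends on finitely many edges. Replacing edges by segments shows that, for every path $\gamma$ from $x$ to $y$,
\begin{equation}\label{eq:replace}
 D_\rho(x,y)\le w(\gamma)+S_\rho(\gamma).
\end{equation}

By the subadditive ergodic theorem and the Lipschitz bound, $D_\rho(0,nx)/n$ converges in probability to a deterministic seminorm $\mu_\rho(x)\le|x|$. For $x\in\Z^d$ it equals $\inf_n\E D_\rho(0,nx)/n$. Exchanging two infima gives $\mu_\rho\downarrow\mu$ as $\rho\to\infty$. Rounding to the lattice gives
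\begin{equation}\label{eq:round}
 |\E D_\rho(x,y)-\E D_\rho(0,y-x)|\le d,\qquad \E D_\rho(x,y)\ge\mu(y-x)-2d .
\end{equation}

\subsection{Known estimates}

We use two inequalities for product measures. The first is the BK inequality \cite{BK}. It bounds the probability that several increasing events, each depending on finitely many edges, are witnessed by disjoint sets of open edges. The bound is the product of their probabilities. The second is a form of Talagrand's inequality.

\begin{lemma}\label{lem:tal}
For $\rho<\infty$, $a\in\R$ and $t,v>0$,
\[
 \Pp\bigl(D_\rho(x,y)\ge a+t\bigr)\,
 \Pp\Bigl(\exists\ \rho\text{-path }\gamma:x\to y,\ w(\gamma)\le a,\ \sum_{e\in\gamma}|e|^2\le v\Bigr)\le e^{-t^2/(4v)} .
\]
\end{lemma}

\begin{proof}
By \cite[Theorem 4.1.1]{Talagrand}, $\Pp(A)\Pp(d_T(\cdot,A)\ge u)\le e^{-u^2/4}$. Here $d_T(\omega,A)$ is the supremum, over non-negative weights of unit $\ell^2$ norm, of the weighted Hamming distance from $\omega$ to $A$. Let $A$ be the first event, and let $\omega$ contain a path $\gamma$ as in the second. In every configuration of $A$, the closed edges of $\gamma$ have total length at least $t$. Hence $d_T(\omega,A)\ge t/\sqrt v$.
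\end{proof}

We also use the following facts from convex geometry; see \cite{Schneider}. A convex body $B\subset\R^d$ with centroid $z$ satisfies $z-B\subset d(B-z)$. Among parallel hyperplane sections of a centrally symmetric convex body, the central one has the largest volume (Brunn). Such a body lies between an ellipsoid and its dilate by $d$ (John). A convex function has a second-order expansion at almost every point (Alexandrov).

\subsection{The length of a path}

The next lemma is a counting argument of the kind used for greedy lattice animals \cite{CGGK}. It also recovers the positivity of $\mu$ from \cite{Berger}.

\begin{lemma}\label{lem:length}
Let $x\in\R^d$, $R\ge1$ and $\lambda\ge0$. With probability at least $1-e^{-\lambda}$, every $R$-path $\gamma$ starting at $x$ satisfies
\begin{equation}\label{eq:length}
 \ell(\gamma)\le C\bigl(w(\gamma)+(1+\lambda)R\bigr).
\end{equation}
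Moreover, for all $x\in\R^d$ and $\rho\ge1$,
\begin{equation}\label{eq:apriori}
 \mu(x)\ge c|x|,\qquad \mu_\rho(x)-\mu(x)\le C\rho^{-\kappa/d}|x| .
\end{equation}
\end{lemma}

\begin{proof}
We have $\sum_{|z|>\rho}\pi(z)\le C\rho^{-\alpha}$. Let $0<a\le1$ and $v_0=x$. Summing over $N\ge0$ and over sequences $(u_i,v_i)_{i\le N}$ of distinct edges, each with an orientation, we get
\[
 \E\sum\exp\Bigl(N-a\sum_{i=1}^N|u_i-v_{i-1}|\Bigr)\le\sum_{N\ge0}(Ca^{-d}\rho^{-\alpha})^N .
\]
This is at most $2$ if $a$ is a large constant times $\rho^{-\alpha/d}$, which is allowed once $\rho\ge\rho_0$. By Markov's inequality, with probability at least $1-2e^{-\lambda'}$ all paths from $x$ satisfy $N_\rho\le C\rho^{-\alpha/d}\ell+\lambda'$.

Apply this to each $\rho=2^i\rho_0<R$, with $\lambda'=\lambda+2+\log(R/\rho)$, and sum over $i$. With probability at least $1-e^{-\lambda}$, all $R$-paths from $x$ satisfy
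\begin{equation}\label{eq:Scrude}
 S_\rho\le C\rho^{-\kappa/d}\ell+C(1+\lambda)R\qquad\text{for all }\rho\ge\rho_0 .
\end{equation}
Since $\ell\le\rho w+S_\rho$, taking $\rho$ to be a large constant gives \eqref{eq:length}.

Now apply \eqref{eq:length}, \eqref{eq:Scrude} and \eqref{eq:replace} to a $D_R$-geodesic from $0$ to $nx$, and let $n\to\infty$. This gives $\mu_R(x)\ge c|x|$ and $\mu_\rho(x)\le\mu_R(x)+C\rho^{-\kappa/d}|x|$. Finally let $R\to\infty$.
\end{proof}

\subsection{Tilts and the scale $\sigma$}

A \emph{tilt} is a point $p$ in the interior of the dual ball $\{p:p\cdot y\le\mu(y)\text{ for all }y\}$. For a tilt $p$, define
\[
 m_p(y):=\mu(y)-p\cdot y,\qquad B_p:=\{m_p\le1\},\qquad \Phi(p):=\vol B_p,\qquad r_p:=\Phi(p)^{1/\kappa}.
\]
The sublevel sets of $\Phi$ are the Santal\'o regions of the dual ball \cite{MW}. Let $z_p$ be the centroid of $B_p$, and let $\|\cdot\|_p$ be the norm with unit ball $B_p-B_p$. The function $m_p$ is subadditive, and
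\[
 \|y\|_p\le m_p(y)\le2\mu(y)\le2|y| .
\]
Since $B_p-B_p\subset(d+1)(B_p-z_p)$, we have
\begin{equation}\label{eq:cone}
 m_p(tz_p+v)\le t\qquad\text{whenever }\|v\|_p\le t/(d+1).
\end{equation}
Integrating over the level sets of $m_p$ gives $\Phi(p)=\frac1{d!}\int e^{-m_p}$ and $\nabla\log\Phi(p)=(d+1)z_p$. In particular $\Phi$ is convex and even, so $r_p\ge r_0$, where $r_0$ corresponds to $p=0$. Also, $\Phi$ tends to infinity at the boundary of the dual ball.

The lens $\cL(x,t)$ is convex and symmetric about $x/2$, and $V(nx,nt)=n^dV(x,t)$ for $n>0$. By convexity, $V(x,t)/t^d$ is non-increasing in $t$. Hence $V(x,t)/t^\alpha$ decreases continuously from $\infty$ to $0$, and \eqref{eq:sigma} has a unique solution. The bounds $c(|x|+t)t^{d-1}\le V(x,t)\le C(|x|+t)^d$ give
\begin{equation}\label{eq:sigmarange}
 c(1+|x|)^{\nu}\le\sigma(x)\le C(1+|x|)^{d/\alpha}.
\end{equation}

\begin{lemma}\label{lem:tilt}
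For all $x\in\R^d$ and $t>0$ there is a tilt $p=p(x,t)$ with $x=tz_p$. Any such tilt satisfies
\begin{equation}\label{eq:VPhi}
 m_p(x)\le t,\qquad V(x,t)\asymp t^d\Phi(p).
\end{equation}
In particular, $r_p\asymp\sigma(x)$ when $t=\sigma(x)$. Furthermore, for every tilt $q$,
\begin{equation}\label{eq:sigmaq}
 \sigma(x)\le C\bigl(r_q+m_q(x)\bigr).
\end{equation}
\end{lemma}

\begin{proof}
Take $p$ to minimize $\log\Phi(p)-(d+1)p\cdot x/t$. Then $x=tz_p$, and so $m_p(x)\le t$. For every tilt $q$,
\[
 \mu(z)+\mu(x-z)-\mu(x)=m_q(z)+m_q(x-z)-m_q(x).
\]
Hence $\cL(x,t)\subset(m_q(x)+t)B_q$. With $q=p$, this is the upper bound on $V$. By \eqref{eq:cone}, $\cL(x,t)$ contains $x/2+v$ whenever $\|v\|_p\le t/(2d+2)$, which is the lower bound. Finally, if $\sigma(x)\ge m_q(x)$, then the inclusion gives $\sigma(x)^\alpha\le(2\sigma(x))^d\Phi(q)$. This proves \eqref{eq:sigmaq}.
\end{proof}

The following lemma lets us pass to smaller scales. It holds for every norm.

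\begin{lemma}\label{lem:radial}
Let $p$ be a tilt.
\begin{enumerate}
\item[(a)] For each $r\in[r_0,r_p]$ there is a tilt $q$ with $r_q=r$ and $m_q\le C(r_p/r)^\kappa m_p$. For $r=r_0$ we may take $q=0$.
\item[(b)] If $0<a\le1$ and $m_p(y)\le ar_p$, then $\min\{|y|,\sigma(y)\}\le Ca^\nu r_p$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Choose $t\in[0,1]$ such that $q=(1-t)p$ has $r_q=r$, taking $t=1$ if $r=r_0$. We may assume $t>0$. Let $\varepsilon$ be the minimum of $m_p$ on $\{\mu=1\}$, and let it be attained at $u$. Since $m_q=(1-t)m_p+t\mu$, we have
\[
 m_q\le(1+t/\varepsilon)m_p,\qquad B_q\subset2B_p\cap\{\mu\le1/t\}.
\]
The sets $B_q+3ku/t$, for integers $0\le k\le t/\varepsilon$, are therefore disjoint subsets of $5B_p$. Thus $t/\varepsilon\le5^d\Phi(p)/\Phi(q)=5^d(r_p/r)^\kappa$.

(b) Put $r=a^\nu r_p$. If $r\ge r_0$, then (a) and \eqref{eq:sigmaq} give $\sigma(y)\le C(r+a^{1-\nu\kappa}r_p)=2Cr$. If $r<r_0$, then (a) with $q=0$ gives $|y|\le C\mu(y)\le Car_p^{1+\kappa}=Cr^{1+\kappa}\le Cr$.
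\end{proof}

For a path $\gamma$ from $x$ to $y$, we define the tilted cost and the tilted distance by
\[
 w_p(\gamma):=w(\gamma)-p\cdot(y-x),\qquad D^p_\rho(x,y):=D_\rho(x,y)-p\cdot(y-x).
\]
The first is additive under concatenation, and the second satisfies the triangle inequality. Both may be negative.

\section{Proof of concentration for the truncated distances}\label{sec:conc}

Let $\theta>0$ be small and let $K$ be large. The numbers $T_j:=2^jKr_0$, $j\ge0$, are called \emph{levels}. A tilt $p$ is \emph{admissible} at level $T$ if $Kr_p\le T$. Until the end of the proof of the next proposition, constants do not depend on $\theta$ or $K$.

\begin{proposition}\label{prop:main}
If $\theta$ is small enough and $K\ge K_0(\theta)$, then for every level $T$, every tilt $p$ admissible at $T$, and all $x,y\in\R^d$,
\begin{equation}\label{eq:main}
 \E\exp\bigl(-D^p_{\theta T}(x,y)/T\bigr)\le100\exp\bigl(-m_p(y-x)/(2T)\bigr).
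\end{equation}
\end{proposition}

The proof is by induction on the level. We take $K$ so large that $\theta T_0\ge2d$. The first lemma says that a path must pay about $T$ in tilted cost for each edge longer than $\theta T$ that it reaches.

\begin{lemma}\label{lem:first}
Suppose that \eqref{eq:main} holds at level $T$, and let $p$ be admissible at $T$. For all $x,y\in\R^d$, $N\ge0$ and $\lambda\ge0$,
\[
 \Pp\bigl(\exists\,\gamma:x\to y,\ N_{\theta T}(\gamma)=N,\ w_p(\gamma)+S_{\theta T}(\gamma)\le(N-\lambda)T\bigr)\le Ce^{-\lambda}\zeta^N,
\]
where $\zeta=C\theta^{-\alpha}\Phi(p)T^{-\kappa}$.
\end{lemma}

\begin{proof}
Let $(u_i,v_i)$, $1\le i\le N$, be the edges of $\gamma$ longer than $\theta T$, in order. Put $v_0=x$ and $u_{N+1}=y$. The rest of $\gamma$ consists of edge-disjoint $\theta T$-paths $\gamma_i$ from $v_i$ to $u_{i+1}$, $0\le i\le N$. An edge $e$ has tilted cost at least $-|e|$, so $\sum_iw_p(\gamma_i)\le(N-\lambda)T$. The integers $k_i=\lceil w_p(\gamma_i)/T\rceil$ thus satisfy $\sum_ik_i\le2N+1-\lambda$.

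By a union bound and the BK inequality, the probability in the lemma is at most
\[
 e^{2N+1-\lambda}\sum_{(u_i,v_i)_{i\le N}}\ \prod_{i=1}^N\pi(v_i-u_i)\prod_{i=0}^N\ \sum_{k\in\Z}e^{-k}\,\Pp\bigl(D^p_{\theta T}(v_i,u_{i+1})\le kT\bigr).
\]
By \eqref{eq:main}, the sum over $k$ is at most $200\exp(-m_p(u_{i+1}-v_i)/(2T))$. For $i=N$ we bound this by $200$. For $i<N$, its sum over $u_{i+1}\in\Z^d$ is at most $CT^d\Phi(p)$, because $m_p$ is $2$-Lipschitz. Each sum over $v_i$ contributes at most $C(\theta T)^{-\alpha}$.
\end{proof}

Since $\zeta\le C\theta^{-\alpha}K^{-\kappa}$, we can choose $K_0(\theta)$ so that $\zeta\le1/2$. Summing over $N$ then shows that, with probability at least $1-e^{-\lambda}$, every path $\gamma$ from $x$ to $y$ satisfies
\begin{equation}\label{eq:count}
 TN_{\theta T}(\gamma)\le w_p(\gamma)+S_{\theta T}(\gamma)+(\lambda+C)T .
\end{equation}
We now combine these bounds over all lower levels.

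\begin{lemma}\label{lem:S}
Let $\theta$ be small. Suppose that \eqref{eq:main} holds at all levels below $T=T_J$, and let $p$ be admissible at $T$. Let $x,y\in\R^d$ and $\lambda\ge0$. With probability at least $1-e^{-\lambda}$, every $\theta T$-path $\gamma$ from $x$ to $y$ satisfies
\begin{equation}\label{eq:S}
 S_\rho(\gamma)\le C(\theta T/\rho)^\kappa\,b\quad\text{for all }\rho>0,\qquad \sum_{e\in\gamma}|e|^2\le C\theta Tb,
\end{equation}
where $b:=(w(\gamma)-\mu(y-x))_++m_p(y-x)+(1+\lambda)T$.
\end{lemma}

\begin{proof}
For each $j<J$ there is a tilt $q_j$, admissible at $T_j$, with $m_{q_j}\le C2^{\kappa(J-j)}m_p$. Indeed, take $p$ itself if it is admissible at $T_j$, and otherwise use Lemma \ref{lem:radial}(a) with $r=T_j/K$. Apply \eqref{eq:count} to $T_j$ and $q_j$, with $\lambda+1+J-j$ in place of $\lambda$. Apply also \eqref{eq:length}, with $R=\theta T$ and with $\lambda+1$. All these bounds hold together with probability at least $1-e^{-\lambda}$.

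Write $X_j=T_jN_{\theta T_j}(\gamma)$. Since $\gamma$ is a $\theta T$-path, $S_{\theta T_j}(\gamma)\le2\theta\sum_{j\le i<J}X_i$. Also $w_{q_j}(\gamma)=w(\gamma)-\mu(y-x)+m_{q_j}(y-x)$. Therefore
\[
 X_j\le C2^{\kappa(J-j)}b+2\theta\sum_{j\le i<J}X_i .
\]
The quantity $X^*=\max_j2^{-\kappa(J-j)}X_j$ thus satisfies $X^*\le Cb+C\theta X^*$, and so $X^*\le Cb$ for small $\theta$. This proves the first bound for $\rho\ge\theta T_0$.

For $\rho<\theta T_0$ we use Lemma \ref{lem:radial}(a) with $q=0$, which gives $\mu\le C2^{\kappa J}m_p$. By \eqref{eq:length}, $S_\rho(\gamma)\le\ell(\gamma)\le C2^{\kappa J}b$, as required. The second bound follows from $\sum_e|e|^2=\int_0^{\theta T}S_\rho(\gamma)\,d\rho$ and $\kappa<1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:main}]
Assume \eqref{eq:main} at all levels below $T$. For $T=T_0$ this assumption is empty. Put
\[
 X=\frac{D_{\theta T}(x,y)-\mu(y-x)}T,\qquad m=\frac{m_p(y-x)}T,\qquad H=1+m+M_+,
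\]
where $M$ is a median of $X$. By Lemma \ref{lem:S}, outside an event of probability $e^{-\lambda}$, the inequality $X\le M$ implies that a geodesic has $\sum_e|e|^2\le C\theta T^2(H+\lambda)$. Lemma \ref{lem:tal} therefore gives
\[
 \Pp(X\ge M+t)\le4e^{-ct^2/(\theta H)},\qquad
 \Pp(X\le M-t)\le2e^{-ct^2/(\theta(H+\lambda))}+e^{-\lambda},
\]
where we took $\lambda=2$ in the first bound. Taking $\lambda=t/\sqrt\theta$ in the second, we obtain
\begin{equation}\label{eq:bern}
 \Pp(|X-M|\ge t)\le7\exp\Bigl(-c\min\Bigl\{\frac{t^2}{\theta H},\frac t{\sqrt\theta}\Bigr\}\Bigr).
\end{equation}
For small $\theta$, integration gives $\E|X-M|\le C\sqrt{\theta H}$ and $\E e^{|X-M|}\le15e^{C\theta H}$. By \eqref{eq:round}, $\E X\ge-1$, so $M_-\le1+C\sqrt{\theta H}$. Since $H\ge1$, it follows for small $\theta$ that
\[
 \E e^{-X-m}\le15\exp\bigl(-m-M_++1+C\sqrt\theta H\bigr)\le15\exp\bigl(-m-M_++1+H/2\bigr)\le100e^{-m/2}.
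\]
This is \eqref{eq:main} at level $T$.
\end{proof}

We now fix $\theta$ and $K$ as in Proposition \ref{prop:main}, requiring also that $1+4\theta\le2^{\kappa/(2d)}$. From here on, constants may depend on them. Lemmas \ref{lem:first} and \ref{lem:S} hold at every level, and we record three consequences.

\begin{cor}\label{cor:conc}
Let $p$ be admissible at level $T$, and put $g(y):=\E D^p_{\theta T}(0,y)+2d$. Then $g$ is subadditive and $g\ge m_p$. For all $x,y\in\R^d$, $0<\eta\le1$ and $\lambda\ge0$,
\[
 \Pp\bigl(|D^p_{\theta T}(x,x+y)-g(y)|\ge\eta g(y)+\lambda T/\eta\bigr)\le Ce^{-c\lambda}.
\]
\end{cor}

\begin{proof}
The first two claims follow from \eqref{eq:round}. In the notation of the last proof, $|\E X-M|\le C\sqrt H$. Hence $H\le C(1+g(y)/T)$ and $|g(y)/T-m-M|\le C\sqrt H$. For $\lambda\ge1$, the number $t=\eta g(y)/T+\lambda/\eta$ satisfies $t\ge\lambda$ and $t^2\ge c\lambda H$. The tail bound now follows from \eqref{eq:bern}.
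\end{proof}

\begin{cor}\label{cor:lower}
For every tilt $p$, all $x,y\in\R^d$ and all $t>0$,
\[
 \Pp\bigl(D(x,y)\le p\cdot(y-x)-t\bigr)\le C\Phi(p)t^{-\kappa}.
\]
\end{cor}

\begin{proof}
Let $T_i\asymp r_p$ be the lowest level at which $p$ is admissible. Suppose that $\gamma$ is a path from $x$ to $y$ with $w_p(\gamma)\le-t$. By \eqref{eq:main}, the probability that there is such a $\theta T_i$-path is at most $100e^{-t/T_i}\le C(r_p/t)^\kappa$.

Otherwise, let $j\ge i$ be the largest index with $N:=N_{\theta T_j}(\gamma)\ge1$. Then $S_{\theta T_j}(\gamma)\le2\theta T_jN\le T_jN$. By Lemma \ref{lem:first} with $\lambda=t/T_j$, summed over $N\ge1$, this has probability at most $Ce^{-t/T_j}\Phi(p)T_j^{-\kappa}$. Summing over $j$ completes the proof.
\end{proof}

\begin{cor}\label{cor:trunc}
Let $x=tz_p$ with $t>0$, and let $p$ be admissible at level $T$. Then
\[
 \mu_{\theta T}(x)\le\mu(x)+Ct(r_p/T)^{\kappa/d}.
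\]
\end{cor}

\begin{proof}
Put $e_j=\mu_{\theta T_j}(x)-\mu(x)$, and let $q$ be admissible at $T_j$. Let $\gamma$ be a $D_{\theta T_{j+1}}$-geodesic from $0$ to $nx$. It satisfies $S_{\theta T_j}\le2\theta T_jN_{\theta T_j}$. By \eqref{eq:count}, with probability at least $1/2$ we therefore have $S_{\theta T_j}(\gamma)\le4\theta(w_q(\gamma)+CT_j)$. Using \eqref{eq:replace} and letting $n\to\infty$, we obtain
\begin{equation}\label{eq:rec}
 e_j\le(1+4\theta)e_{j+1}+m_q(x).
\end{equation}

For $T_j\ge T$, put $t_j=At(r_p/T_j)^{\kappa/d}$, with $A$ a large constant. If $t_j\ge t$, take $q=p$. Otherwise take $q=p(x,t_j)$. This tilt is admissible at $T_j$, because \eqref{eq:VPhi} gives
\[
 \Phi(q)\le CV(x,t)t_j^{-d}\le C(t/t_j)^d\Phi(p)=CA^{-d}T_j^\kappa .
\]
In both cases $m_q(x)\le t_j$. Now iterate \eqref{eq:rec}. Since $1+4\theta\le2^{\kappa/(2d)}$, the resulting series is geometric and convergent, and the remainder tends to zero by \eqref{eq:apriori}.
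\end{proof}

\section{Connecting the graph distance to the limit norm}\label{sec:mean}

Section \ref{sec:conc} controls the deviations of $D$ below $\mu$. We now bound the deviations above $\mu$ on the same scale.

\subsection{The upper bound on the distance}

\begin{proposition}\label{prop:upper}
For all $x,y\in\R^d$, $\lambda\ge0$ and $\rho\ge C\sigma(y)$,
\[
 \Pp\bigl(D_\rho(x,x+y)>\mu(y)+C\lambda\sigma(y)\bigr)\le e^{1-\lambda}.
\]
\end{proposition}

\begin{proof}
We choose a large constant $M$, set $\xi=M^{-4}$, and then choose $\Lambda$ large in terms of $M$. In this proof, constants $c,C$ do not depend on $M$ or $\Lambda$. Put
\[
 \tau(y):=\min\{|y|,\Lambda\sigma(y/\Lambda)\}.
\]
Since $\cL(y/\Lambda,t)\subset\cL(y,t)$, we have $\tau(y)\le\Lambda\sigma(y)$. It therefore suffices to prove that, for all $x$, all $y\ne0$ and all $\lambda\ge1$,
\begin{equation}\label{eq:U}
 \Pp\bigl(D_{\tau(y)/\sqrt\Lambda}(x,x+y)>\mu(y)+\lambda\tau(y)\bigr)\le e^{1-\lambda}.
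\end{equation}
This is trivial when $\tau(y)=|y|$. Otherwise $t:=\tau(y)=\Lambda\sigma(y/\Lambda)\ge c\Lambda$. By induction, we may then assume \eqref{eq:U} for all $y'$ with $\tau(y')\le t/2$.

Let $p=p(y,t)$, so that $y=tz_p$. Lemma \ref{lem:tilt}, applied to $y/\Lambda$, gives $r_p\asymp t/\Lambda$. For large $\Lambda$ there is a level $T\in(t/(2\sqrt\Lambda),t/\sqrt\Lambda]$, and $p$ is admissible at $T$. Write $D^*=D^p_{\theta T}$, and let $g$ be as in Corollary \ref{cor:conc}. We will show that
\begin{equation}\label{eq:goal}
 g(y)\le m_p(y)+t/4 .
\end{equation}
Given this, Corollary \ref{cor:conc} with $\eta=1/10$ bounds the probability in \eqref{eq:U} by $Ce^{-c\lambda\sqrt\Lambda}$. For large $\Lambda$ this is at most $e^{1-\lambda}$, which closes the induction.

\medskip\noindent\emph{Step 1: short connections.}
Suppose that $m_p(y')\le at$, where $a$ is at most a small constant $a_0$. Lemma \ref{lem:radial}(b), applied to $y'/\Lambda$, gives $\tau(y')\le Ca^\nu t\le\theta t/2$. So the induction hypothesis applies to $y'$, and $\tau(y')/\sqrt\Lambda\le\theta T$. Hence, for all $x$ and all $\lambda\ge0$,
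\begin{equation}\label{eq:short}
 \Pp\bigl(D^*(x,x+y')>C(1+\lambda)a^\nu t\bigr)\le e^{-\lambda}.
\end{equation}

\medskip\noindent\emph{Step 2: chaining.}
For $u\in\R^d$, let $\mathcal C(u)$ be the closed $\|\cdot\|_p$-ball of radius $\xi t$ about $u$. Put $u^\pm=u\pm3(d+1)\xi y$. We claim that, with probability at least $1-e^{-\lambda}$,
\begin{equation}\label{eq:chain}
 \max\{D^*(u^-,x),D^*(x,u^+)\}\le C(1+\lambda)\xi^\nu t\qquad\text{for all }x\in\mathcal C(u).
\end{equation}
For each $k\ge0$, take a $2^{-k}\xi t$-net of $\mathcal C(u)$ with at most $C2^{dk}$ points. For $k=0$ take $\{u\}$. Let $x_k$ be a point of the $k$th net nearest to $x$, and put $x_k^-=x_k-3(d+1)2^{-k}\xi y$. Then $x_0^-=u^-$ and $x_k^-\to x$. Since $\|x_{k+1}-x_k\|_p\le3\cdot2^{-k-1}\xi t$, we get from \eqref{eq:cone} that
\[
 m_p(x_{k+1}^--x_k^-)\le3(d+1)2^{-k-1}\xi t .
\]
There are at most $C4^{dk}$ possible pairs $(x_k^-,x_{k+1}^-)$. By \eqref{eq:short} and a union bound, outside an event of probability $e^{-\lambda}/2$, all these pairs satisfy
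\[
 D^*(x_k^-,x_{k+1}^-)\le C(1+\lambda+k)(2^{-k}\xi)^\nu t .
\]
Summing over $k$ bounds $D^*(u^-,x)$. The points $x_k+3(d+1)2^{-k}\xi y$ give the same bound for $D^*(x,u^+)$. This proves \eqref{eq:chain}.

For $u,v\in\R^d$, define
\[
 W(u,v):=(1-\xi)\,g(v^+-u^-)-\min_{x\in\mathcal C(u),\ x'\in\mathcal C(v)}D^*(x,x').
\]
This is an increasing function of finitely many edges. Apply \eqref{eq:chain} at $u$ and $v$, and apply Corollary \ref{cor:conc} with $\eta=\xi$ to $D^*(u^-,v^+)$. For large $\Lambda$ we have $T/\xi\le\xi t$. The triangle inequality then gives, for some constant $C_1$,
\begin{equation}\label{eq:W}
 \Pp\bigl(W(u,v)\ge kC_1\xi^\nu t\bigr)\le Ce^{-k},\qquad k\ge0 .
\end{equation}

\medskip\noindent\emph{Step 3: the skeleton of a long geodesic.}
Let $n$ be large, let $\gamma$ be a $D_{\theta T}$-geodesic from $0$ to $ny$, and put $h=t/M$. Each edge of $\gamma$ has $\|\cdot\|_p$-length at most $2\theta T\le h$. We can therefore cut $\gamma$ into consecutive pieces $\gamma_1,\dots,\gamma_N$ whose displacements have $\|\cdot\|_p$-norm at most $2h$, and at least $h$ except for the last piece.

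Fix a maximal $\xi t$-separated subset of $(\R^d,\|\cdot\|_p)$ that contains $0$ and $ny$. Let $u_0=0,u_1,\dots,u_N=ny$ be points of this set nearest to the endpoints of the pieces, and put $y_i=u_i^+-u_{i-1}^-$. For large $M$,
\begin{equation}\label{eq:skeleton}
 \|y_i\|_p\le3h\ \ (i\le N),\qquad \|y_i\|_p\ge h/2\ \ (i<N),\qquad \sum_{i=1}^Ny_i=n'y,
\end{equation}
where $n'=n+6(d+1)\xi N\ge n$.

Let $k_i$ be the integer part of $((1-\xi)g(y_i)-w_p(\gamma_i))_+/(C_1\xi^\nu t)$. If $k_i\ge1$, then the edges of $\gamma_i$ witness the event $W(u_{i-1},u_i)\ge k_iC_1\xi^\nu t$. Given $u_{i-1}$, there are at most $C\xi^{-d}$ choices for $u_i$. By \eqref{eq:W} and the BK inequality, the probability that there are $N$ pieces and $\sum_ik_i\ge LN$ is at most $(C\xi^{-d}e^{-L/2})^N$. This is at most $4^{-N}$ for $L=C\log(1/\xi)$. Since $\nu>1/2$, we have $(L+1)C_1\xi^\nu\le M^{-2}$ for large $M$. Thus, with probability at least $2/3$,
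\begin{equation}\label{eq:sumg}
 (1-\xi)\sum_{i=1}^Ng(y_i)\le w_p(\gamma)+NtM^{-2}.
\end{equation}

We have $r_p/T\le C\Lambda^{-1/2}$. If $\Lambda$ is large, Corollary \ref{cor:trunc} therefore shows that $w_p(\gamma)\le n(m_p(y)+\xi t)$ with probability tending to one as $n\to\infty$. Fix $n$ and a configuration in which this bound and \eqref{eq:sumg} both hold. Since $g(y_i)\ge\|y_i\|_p$ and $m_p(y)\le t$, \eqref{eq:skeleton} and \eqref{eq:sumg} give $N\le CMn$. Inserting this into \eqref{eq:sumg}, we get
\[
 \sum_{i=1}^Ng(y_i)\le n\bigl(m_p(y)+Ct/M\bigr).
\]

\medskip\noindent\emph{Step 4: rounding.}
Dividing by $n'$, we have found deterministic vectors $y_i$ with $\|y_i\|_p\le3h$, and weights $\lambda_i\ge0$, such that
\[
 \sum_i\lambda_iy_i=y,\qquad\sum_i\lambda_ig(y_i)\le m_p(y)+Ct/M .
\]
By Carath\'eodory's theorem for cones in $\R^{d+1}$, we may assume that at most $d+1$ weights are non-zero. Put $a=3(d+1)^2/M$ and $n_i=\lfloor(1-a)\lambda_i\rfloor$. Then
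\[
 y':=y-\sum_in_iy_i=ay+v,\qquad\text{where }\|v\|_p\le3(d+1)h=at/(d+1).
\]
By \eqref{eq:cone}, $m_p(y')\le at$. So \eqref{eq:short} gives $g(y')\le CM^{-\nu}t+2d$. Since $g$ is subadditive and non-negative,
\[
 g(y)\le\sum_in_ig(y_i)+g(y')\le m_p(y)+CM^{-\nu}t+2d .
\]
As $t\ge c\Lambda$, this proves \eqref{eq:goal} for large $M$ and $\Lambda$.
\end{proof}

\subsection{The two tails}

We prove the tail bounds for all $x\in\R^d$.

\begin{proof}[Proof of Theorem \ref{thm:fluct}(i)]
Write $\sigma=\sigma(x)$ and $p=p(x,\sigma)$. Choose a level $T\asymp\sigma$ so large that $p$ is admissible and Proposition \ref{prop:upper} applies with $\rho=\theta T$. By that proposition and Lemma \ref{lem:S}, with probability at least $1/2$ there is a $\theta T$-path $\gamma$ from $0$ to $x$ with
\[
 w(\gamma)\le\mu(x)+C\sigma,\qquad S_\rho(\gamma)\le C(\sigma/\rho)^\kappa\sigma\quad\text{for all }\rho>0 .
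\]
Let $\lambda\ge1$ and $\rho=\sigma\lambda^{-1/\kappa}$. Replace the edges of $\gamma$ longer than $\rho$ by segments. The new path has cost at most $\mu(x)+C_2\lambda\sigma$, and its edges satisfy
\[
 \sum_e|e|^2\le\int_0^\rho S_{\rho'}(\gamma)\,d\rho'\le C\sigma^2\lambda^{1-1/\kappa}.
\]
Since $D\le D_{\theta T}$, Lemma \ref{lem:tal} gives
\[
 \Pp\bigl(D(0,x)\ge\mu(x)+(C_2+1)\lambda\sigma\bigr)\le2\exp(-c\lambda^{1+1/\kappa}).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:fluct}(ii)]
For the upper bound, let $p=p(x,t/2)$. Then $\mu(x)-t\le p\cdot x-t/2$, so the bound follows from Corollary \ref{cor:lower} and \eqref{eq:VPhi}. This argument applies to every $t>0$.

For the lower bound, let $p=p(x,t)$. Since $t\ge\sigma(x)$, we have $V(x,t)\le t^\alpha$ and hence $r_p\le Ct$. Let $L$ be a large constant. If the constant in the condition $t\le c|x|$ is small, then $Lt\le\mu(x)/4$, and $t$ is large by \eqref{eq:sigmarange}. Consider the pairs $u,v\in\Z^d$ with
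\[
 \|u-x/2\|_p\le\frac t{4d+4},\qquad\Bigl|v-u-\frac{Lt}{\mu(x)}\,x\Bigr|\le t .
\]
There are at least $cV(x,t)t^d$ of them, and each is open with probability at least $c_Lt^{-s}$. So at least one is open with probability at least $c_LV(x,t)t^{-\alpha}$.

For each such pair, \eqref{eq:cone} gives $m_p(u)+m_p(x-v)\le3t$. Since $p\cdot x\ge\mu(x)/2$, we also have $p\cdot(v-u)\ge(L/2-1)t$. Hence
\[
 \mu(u)+\mu(x-v)\le\mu(x)-(L/2-4)t .
\]
By \eqref{eq:sigmaq}, $\sigma(u)$ and $\sigma(x-v)$ are at most $Ct$. By Proposition \ref{prop:upper}, with probability at least $1/2$,
\[
 D_{Ct}(0,u)+D_{Ct}(v,x)\le\mu(u)+\mu(x-v)+Ct .
\]
These constants $C$ do not depend on $L$. For large $L$, the last event is therefore independent of the states of all the pairs above. Conditioning on the first open pair in a fixed order, we find that $D(0,x)\le\mu(x)-t$ with conditional probability at least $1/2$.
\end{proof}

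\section{Proofs of the main theorems}\label{sec:shape}

In this section we write
\[
 \Delta(y_1,y_2):=\mu(y_1)+\mu(y_2)-\mu(y_1+y_2),\qquad\delta(u,v):=\mu(u+v)+\mu(u-v)-2\mu(u).
\]

\subsection{Proof of Theorem \ref{thm:shape}}

\begin{lemma}\label{lem:key}
There is $C_3\ge1$ such that, for all $y_1,y_2\in\R^d$,
\[
 \sigma(y_1+y_2)\le C_3\bigl(\sigma(y_1)+\sigma(y_2)+\Delta(y_1,y_2)\bigr).
\]
\end{lemma}

\begin{proof}
Put $x=y_1+y_2$ and $Y=D(0,x)-\mu(x)$. By \eqref{eq:sigmarange}, we may assume that $|x|$ is large. Theorem \ref{thm:fluct}(ii) with $t=\sigma(x)$ gives $\E Y_-\ge c\sigma(x)$. Since $\E Y\ge-2d$, it follows that $\E Y_+\ge c\sigma(x)$. On the other hand,
\[
 Y_+\le(D(0,y_1)-\mu(y_1))_++(D(y_1,x)-\mu(y_2))_++\Delta(y_1,y_2).
\]
Take expectations and apply Proposition \ref{prop:upper}.
\end{proof}

The rest of the proof of Theorem \ref{thm:shape} is deterministic.

\begin{lemma}\label{lem:reflect}
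There are $\varepsilon,c,C>0$ such that $\delta(y_1,\varepsilon y_2)\le C\Delta(y_1,y_2)$ whenever $\mu(y_2)\le c\mu(y_1)$.
\end{lemma}

\begin{proof}
Assume that $y_2\ne0$. Put $x=y_1+y_2$ and $\Delta=\Delta(y_1,y_2)$, so that $\Delta\le2\mu(y_2)$. Fix $t$ with $2C_3\Delta<t\le5C_3\mu(y_2)$. Choose a real $n>0$ with $n^dV(x,t)=(nt)^\alpha$, that is, $\sigma(nx)=nt$. Lemma \ref{lem:key} gives $\sigma(ny_i)\ge nt/(4C_3)$ for some $i\in\{1,2\}$. Hence $V(ny_i,nt)\ge c(nt)^\alpha$, and so
\[
 V(y_i,t)\ge cV(x,t)\ge cV(x,2t).
\]

By the triangle inequality, $\cL(y_i,t)\subset\cL(x,2t)$. Taking difference sets, we see that the symmetric convex bodies
\[
 A:=\cL(y_i,t)-y_i/2,\qquad B:=\cL(x,2t)-x/2
\]
satisfy $A\subset B$ and $\vol A\ge c\vol B$. This forces $\varepsilon B\subset A$ for some constant $\varepsilon\in(0,1)$. Indeed, if $b\in B$ and $b/k\notin2A$, then the $k+1$ sets $A+lb/k$, $0\le l\le k$, are disjoint subsets of $2B$, which bounds $k$.

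Let $j=3-i$. Both $0$ and $y_j$ lie in $\cL(x,2t)$. Hence $y_j/2\in B$, and so $\varepsilon y_j/2\in A$. This says that $\delta(y_i,\varepsilon y_j)\le2t$. If $\mu(y_2)/\mu(y_1)$ is small, then $i=2$ is impossible, because
\[
 \delta(y_2,\varepsilon y_1)\ge2\varepsilon\mu(y_1)-2\mu(y_2)>2t .
\]
Thus $i=1$, and we let $t\downarrow2C_3\Delta$.
\end{proof}

The next proposition contains Theorem \ref{thm:shape}.

\begin{proposition}\label{prop:doubling}
The norm $\mu$ is differentiable away from $0$. There are $1<a_1\le a_2<\infty$ with the following property. Suppose that $1/2\le|u|_2\le2$ and $|v|_2\le1$, and that the lines $\R u$ and $\R v$ make an angle of at least $\pi/4$. Then, for all $L\ge1$,
\begin{gather}
 cL^{a_1}\delta(u,v/L)\le\delta(u,v)\le CL^{a_2}\delta(u,v/L),\qquad
 c|v|^{a_2}\le\delta(u,v)\le C|v|^{a_1},\label{eq:power}\\
 c\,\delta(u,v)\le\mu(u+v)-\mu(u)-\nabla\mu(u)\cdot v\le\delta(u,v).\label{eq:onesided}
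\end{gather}
\end{proposition}

\begin{proof}
First let $u,v$ be orthonormal. Put $f(t)=\mu(u+tv)$, and let $\mathfrak m$ be the measure $f''$. Fix a large constant $R$, and let $h\ne0$ and $t,t+h\in[-3R,3R]$. We apply Lemma \ref{lem:reflect} to $y_1=u+tv$ and $y_2=a(u+(t+h)v)$, where $a>0$ is a small constant. By homogeneity,
\begin{align*}
 \Delta(y_1,y_2)&=f(t)+af(t+h)-(1+a)f\Bigl(t+\frac{ah}{1+a}\Bigr),\\
 \delta(y_1,\varepsilon y_2)&=(1+\varepsilon a)f\Bigl(t+\frac{\varepsilon ah}{1+\varepsilon a}\Bigr)+(1-\varepsilon a)f\Bigl(t-\frac{\varepsilon ah}{1-\varepsilon a}\Bigr)-2f(t).
\end{align*}
Both expressions are integrals of tent functions against $\mathfrak m$. The first is at most $|h|\mathfrak m(I)$, where $I$ is the open interval between $t$ and $t+h$. The second is at least $c|h|\mathfrak m([t-c|h|,t+c|h|])$. Therefore
\[
 \mathfrak m([t-c|h|,t+c|h|])\le C\mathfrak m(I).
\]
In other words, extending an interval at either end by a fixed fraction of its length multiplies its mass by at most a constant. Iterating, we find that adjacent intervals of equal length in $[-R,R]$ have comparable mass. Repeated bisection then gives $1<a_1\le a_2$ such that
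\begin{equation}\label{eq:measure}
 c(|I|/|J|)^{a_1-1}\mathfrak m(J)\le\mathfrak m(I)\le C(|I|/|J|)^{a_2-1}\mathfrak m(J)
\end{equation}
for all intervals $J\subset I\subset[-R,R]$. Moreover, $\mathfrak m([-R,R])\asymp1$ for large $R$, because $f$ is $C$-Lipschitz, $f(0)\le C$ and $f(t)\ge c|t|$. All these constants are uniform in $u$ and $v$.

By \eqref{eq:measure}, $\mathfrak m$ has no atom at $0$. Thus the convex function $\mu$ has two-sided derivatives at $u$ along an orthonormal basis containing $u$, and so it is differentiable there. For $h>0$, the second difference $f(t+h)+f(t-h)-2f(t)$ and the one-sided difference $f(t+h)-f(t)-hf'(t)$ both lie between $\frac h2\mathfrak m([t,t+h/2])$ and $h\mathfrak m([t-h,t+h])$.

For general $u,v$ as in the statement, the line $u+\R v$ is at distance of order one from the origin. After a bounded rescaling it has the form just considered. So \eqref{eq:power} and \eqref{eq:onesided} follow from \eqref{eq:measure}.
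\end{proof}

\subsection{Proof of Theorem \ref{thm:fluct}(iii)}

Let $1/2\le|u|_2\le2$, and let $P$ be a hyperplane through $0$ that makes an angle of at least $\pi/4$ with $u$. Put
\[
 \Sigma(u,\varepsilon):=\{v\in P:\delta(u,v)\le\varepsilon\}.
\]
Then $u+\Sigma(u,\varepsilon)$ is a central section of $\cL(2u,\varepsilon)$. For $\varepsilon\le1$, this lens has bounded diameter and contains $0$ and $2u$. By convexity and Brunn's theorem, its volume is comparable to the $(d-1)$-dimensional volume $|\Sigma(u,\varepsilon)|$. Hence
\begin{equation}\label{eq:section}
 V(2nu,t)\asymp n^d|\Sigma(u,t/n)|,\qquad0<t\le n .
\end{equation}
By \eqref{eq:power}, for $\lambda\ge1$ and $\lambda\varepsilon\le c$,
\begin{equation}\label{eq:nested}
 c\lambda^{1/a_2}\,\Sigma(u,\varepsilon)\subset\Sigma(u,\lambda\varepsilon)\subset C\lambda^{1/a_1}\,\Sigma(u,\varepsilon).
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:fluct}(iii)]
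Tightness follows from part (i) and the upper bound in part (ii), which we proved for all $t>0$. Let $Z$ be a subsequential limit. By parts (i) and (ii), \eqref{eq:section} and \eqref{eq:nested}, for all $\lambda\ge2$,
\[
 c\lambda^{-\alpha}\le\Pp(Z\le-\lambda)\le C\lambda^{-\alpha'},\qquad\Pp(Z\ge\lambda)\le C\exp(-c\lambda^{1+1/\kappa}),
\]
where $\alpha':=\alpha-(d-1)/a_1>1+\kappa$. The first inequality shows that $Z$ is neither constant nor Gaussian.

Suppose that $Z$ is stable of index $a<2$. We use the tail asymptotics of stable laws from \cite[Section 1.2]{ST}. First, $\Pp(|Z|>\lambda)\asymp\lambda^{-a}$. Hence $a\ge\alpha'>1$, and $Z$ is totally skewed to the left. Second, such a law satisfies $-\log\Pp(Z>\lambda)\asymp\lambda^{a/(a-1)}$. But $a>1+\kappa$ implies $a/(a-1)<1+1/\kappa$, which contradicts the bound on the right tail.
\end{proof}

\subsection{Proof of Theorem \ref{thm:exponent}}

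Put $G(u,\varepsilon):=|\Sigma(u,\varepsilon)|\,\varepsilon^{-(d-1)/2}$. By \eqref{eq:sigma} and \eqref{eq:section}, the number $\sigma=\sigma(2nu)$ satisfies
\begin{equation}\label{eq:flory}
 \sigma^{\alpha-(d-1)/2}\asymp n^{(d+1)/2}\,G(u,\sigma/n),
\end{equation}
and $\sigma/n\to0$. Note that $\chi=(d+1)/(2\alpha-d+1)$. By Alexandrov's theorem, almost every direction $u$ satisfies $\delta(u,v)\le C_u|v|^2$, and hence $\liminf_{\varepsilon\to0}G(u,\varepsilon)>0$. This proves the second assertion of the theorem.

For the first assertion, fix a unit vector $u_0$ and let $P=u_0^\perp$. We must find points $u\in u_0+P$, arbitrarily close to $u_0$, for which $G(u,\varepsilon)$ stays bounded away from $0$ and $\infty$ as $\varepsilon\to0$. Below, all points lie in $u_0+P$ near $u_0$, and $\varepsilon$ is small. The next lemma follows the treatment of sections in the theory of the Monge--Amp\`ere equation \cite{Caffarelli}.

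\begin{lemma}\label{lem:touch}
\begin{enumerate}
\item[(a)] If $u'\in u+\frac12\Sigma(u,\varepsilon)$, then $\frac14\Sigma(u,\varepsilon)\subset\Sigma(u',\varepsilon)\subset C\Sigma(u,\varepsilon)$.
\item[(b)] There are $u^\uparrow,u^\downarrow\in u+\frac12\Sigma(u,\varepsilon)$ such that, for all $\varepsilon'\le\varepsilon$,
\[
 G(u^\uparrow,\varepsilon')\ge cG(u,\varepsilon),\qquad G(u^\downarrow,\varepsilon')\le CG(u,\varepsilon).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
For $v\in P$, put $F(v)=(\mu(u+v)-\mu(u)-\nabla\mu(u)\cdot v)/\varepsilon$. Then $0\le F\le1$ on $\Sigma(u,\varepsilon)$.

(a) For $v\in\frac12\Sigma(u,\varepsilon)$, this bound gives $\delta(u',v)\le2\varepsilon$, and so $\delta(u',v/2)\le\varepsilon$. That is the first inclusion. Together with \eqref{eq:nested}, it shows that $u\in u'+\frac12\Sigma(u',C\varepsilon)$. Exchanging the roles of $u$ and $u'$ gives $\Sigma(u',C\varepsilon)\subset4\Sigma(u,C\varepsilon)$, and the second inclusion follows.

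(b) By John's theorem, there is a Euclidean norm $\|\cdot\|$ on $P$ with
\[
 \{\|v\|\le1\}\subset\Sigma(u,\varepsilon)\subset\{\|v\|\le d\}.
\]
By \eqref{eq:power} and \eqref{eq:onesided}, there is a constant $c_1>0$ with $F(v)>c_1$ for $\|v\|\ge1/2$. On the unit ball, let $v^\uparrow$ maximize $F(v)-4\|v\|^2$, and let $v^\downarrow$ minimize $F(v)-c_1\|v\|^2$. Comparison with $v=0$ shows that both points have norm at most $1/2$. Put $u^\uparrow=u+v^\uparrow$ and $u^\downarrow=u+v^\downarrow$. Then, for $\|v\|\le1/2$,
\[
 \delta(u^\uparrow,v)\le8\varepsilon\|v\|^2,\qquad\delta(u^\downarrow,v)\ge2c_1\varepsilon\|v\|^2 .
\]
Thus $\Sigma(u^\uparrow,\varepsilon')$ contains a ball of radius $c\sqrt{\varepsilon'/\varepsilon}$. By convexity, $\Sigma(u^\downarrow,\varepsilon')$ lies in a ball of radius $C\sqrt{\varepsilon'/\varepsilon}$.
\end{proof}

\begin{proof}[Proof of the first assertion of Theorem \ref{thm:exponent}]
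Fix a small $\varepsilon_0$ and a large constant $H$, and put $G_0=G(u_0,\varepsilon_0)$. We construct $(u_{k+1},\varepsilon_{k+1})$ by applying Lemma \ref{lem:touch}(b) at $(u_k,\varepsilon_k)$.
\begin{itemize}
\item For even $k$, put $u_{k+1}=u_k^\uparrow$, and let $\varepsilon_{k+1}$ be the largest $\varepsilon\le\varepsilon_k$ with $G(u_{k+1},\varepsilon)=HG_0$.
\item For odd $k$, put $u_{k+1}=u_k^\downarrow$, and let $\varepsilon_{k+1}$ be the largest $\varepsilon\le\varepsilon_k$ with $G(u_{k+1},\varepsilon)=G_0/H$.
\end{itemize}
If there is no such $\varepsilon$, we put $\varepsilon_{k+1}=0$ and stop.

By Lemma \ref{lem:touch}(a), $G(u_{k+1},\varepsilon_k)\asymp G(u_k,\varepsilon_k)$. For large $H$, this value is below $HG_0$ when $k$ is even, and above $G_0/H$ when $k$ is odd. Since $G$ is continuous in $\varepsilon$, Lemma \ref{lem:touch}(b) gives
\begin{equation}\label{eq:window}
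 cG_0/H\le G(u_{k+1},\varepsilon)\le CHG_0\qquad\text{for }\varepsilon_{k+1}<\varepsilon\le\varepsilon_k .
\end{equation}
If the construction stops, we take $u$ to be the last point. Otherwise, note from \eqref{eq:nested} that $G(u_{k+1},\cdot)$ changes by at most a factor $C(\varepsilon_k/\varepsilon_{k+1})^C$ on this range. So the ratios $\varepsilon_k/\varepsilon_{k+1}$ are uniformly large when $H$ is large. By \eqref{eq:nested} and Lemma \ref{lem:touch}(a), we then have
\[
 \Sigma(u_{k+1},\varepsilon_{k+1})\subset\tfrac12\Sigma(u_k,\varepsilon_k).
\]
Hence $u_k$ converges to a point $u$, and $u\in u_k+\Sigma(u_k,\varepsilon_k)$ for every $k$. For $\varepsilon_{k+1}<\varepsilon\le\varepsilon_k$, this gives $u\in u_{k+1}+\frac12\Sigma(u_{k+1},C\varepsilon)$, and therefore $G(u,\varepsilon)\asymp G(u_{k+1},\varepsilon)$.

In both cases $u\in u_0+\Sigma(u_0,\varepsilon_0)$, and \eqref{eq:window} shows that $G(u,\varepsilon)$ stays bounded away from $0$ and $\infty$ as $\varepsilon\to0$. By \eqref{eq:flory}, $\sigma(nu)\asymp n^\chi$, with constants depending on $u$. Since $\Sigma(u_0,\varepsilon_0)$ shrinks to $\{0\}$ as $\varepsilon_0\to0$, such directions are dense.
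\end{proof}

\end{document}
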